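\documentclass[a4paper,reqno,oneside]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\zb}{\bar{z}}
\newcommand{\Span}[1]{\operatorname{span}\{#1\}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{On algebraic minimal and Willmore surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
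\subjclass[2020]{53C42 (primary), 53A31, 53C43, 14P05 (secondary)}

\begin{document}

\begin{abstract}
  We determine which closed minimal surfaces in $S^n$, and which closed
  Willmore surfaces in $S^4$, of non-zero Euler characteristic are real
  algebraic. They are exactly those obtained from holomorphic curves by
  the constructions that classify the surfaces of genus zero. In
  particular, great spheres and Clifford tori are the only closed
  embedded minimal surfaces in $S^3$ that are algebraic. Lawson's
  surfaces of genus at least two are therefore transcendental, and so
  are the Willmore minimisers of these genera in $S^3$ and $S^4$.
\end{abstract}
\maketitle

\section*{Introduction}

Every minimal $2$-sphere in $S^n$ is the projection of a holomorphic
curve \cite{Cal67}. Harmonicity of the conformal Gauss map leads to a
similar description of Willmore $2$-spheres in $S^3$ and $S^4$
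\cite{Bry84,Eji88,Mus90,Mon00}: each is the twistor projection of a
rational curve in $\CP^3$ or, after stereographic projection, the real
part of a rational null curve in $\C^4$. (For higher codimension, see
\cite{MWW17,MPW25}.) As a result, these surfaces are \emph{algebraic}:
they lie in real algebraic sets of dimension two. The same
constructions give algebraic examples of every genus \cite{Bry82}.

Which other closed minimal or Willmore surfaces are algebraic? For
minimal submanifolds of spheres, the question goes back to Hsiang
\cite{Hsi67}. Among tori, both possibilities occur. The Clifford torus
and, more generally, Lawson's tori and Klein bottles $\tau_{m,k}$ are
algebraic \cite{Law70}, while the equivariant examples of
Hsiang--Lawson \cite{HsiLaw71} include transcendental ones. The cubic
minimal surfaces of $S^3$ were classified by Perdomo \cite{Per07}.
However, as far as we know, it has not been decided whether $S^3$
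contains an algebraic minimal surface of higher genus, nor even whether
Lawson's surfaces $\xi_{m,k}$ are algebraic.

In this paper, we answer the question whenever the Euler characteristic
is non-zero. We prove (Theorem~\ref{th:main}) that \emph{a closed
  immersed surface with $\chi\neq0$, which is minimal in $S^n$ or
  Willmore in $S^4$, is algebraic if and only if it comes from a
  holomorphic curve by one of the constructions above}. There is no
hypothesis on degree, symmetry or embeddedness. It follows that no
closed minimal surface in $S^3$ with $\chi<0$ is algebraic, that the
Clifford cone is the only algebraic minimal hypercone in $\R^4$ with an
isolated singularity, and that Willmore minimisers of genus at least
two in $S^3$ or $S^4$ are transcendental. We do not classify the
algebraic tori.

The argument runs as follows. A surface $\HH/\Gamma$ of genus at least
two that is not of the classical kind carries a non-zero holomorphic
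differential (\S\ref{sec:diff}). Its associated flat connections cannot
then have diagonalisable holonomy for infinitely many values of the
spectral parameter (\S\ref{sec:killing}). The immersion continues
meromorphically to $\HH\times\overline{\HH}$, and the restriction on
holonomy prevents the continuation from descending to a product of
compact curves (\S\ref{sec:complex}). On the other hand, if the surface
is algebraic, a zero of the differential forces just such a descent
(\S\ref{sec:alg}). The tools of \S\S\ref{sec:killing}--\ref{sec:complex}
come from the integrable systems theory of harmonic maps
\cite{Uhl89,BFPP93,DPW98}; the descent, and its effect on holonomy, are
the main new points. For the conformal Gauss map, we use the invariant
formulation of Burstall \cite{Bur19}.

\section{Harmonic maps and holomorphic differentials}
\label{sec:diff}

Let $\Sigma$ be a closed, connected Riemann surface. Equip $\R^N$ with
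a non-degenerate inner product $(\,,\,)$, extended bilinearly to
$\C^N$. We use the same symbol for a real bundle and its
complexification, and $z$ is always a local holomorphic coordinate.

A non-degenerate subbundle $V$ of $\Sigma\times\R^N$ splits the trivial
connection as $\dd=\cD+\cN$. Here $\cD$ is a metric connection for
which $V$ and $V^\perp$ are parallel, and $\cN$ is a skew $1$-form that
exchanges them. Since $\dd$ is flat,
\begin{equation}
  \label{eq:gauss}
  [\cD_z,\cD_{\zb}]=-[\cN_z,\cN_{\zb}].
\end{equation}
As a map to the Grassmannian, $V$ is harmonic when $\cD_{\zb}\cN_z=0$.
The metric connections
\begin{equation*}
  \dd_\lambda=\cD+\lambda^{-1}\cN^{1,0}+\lambda\cN^{0,1},
  \qquad\lambda\in\C^\times,
\end{equation*}
are then flat, and they are real for $|\lambda|=1$.

Now let $f:\Sigma\to S^n\subset\R^{n+1}$ be a conformal immersion. We
treat two cases side by side:
\begin{enumerate}
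\item[(M)] $f$ is minimal. We take $\R^N=\R^{n+1}$, $\sigma=f$ and
  $V=\Span{\sigma}$.
\item[(W)] $f$ is Willmore and $n=4$. We take $\R^N=\R^{5,1}$, the null
  lift $\sigma=(f,1)$ and the conformal Gauss map
  $V=\Span{\sigma,\sigma_z,\sigma_{\zb},\sigma_{z\zb}}$.
\end{enumerate}
In both cases, $V$ is harmonic and $f$ is real analytic (see
\cite{Bry84,Eji88} for (W)). Case (W) includes Willmore surfaces in
$S^3$.

We shall need an elementary fact. If $u_1,u_2,\dots$ are the successive
$z$-derivatives of a section $u_1$ for some metric connection, and
$(u_j,u_j)\equiv0$ for $j<r$, then induction on $i+j$ gives
\begin{equation}
  \label{eq:iso}
  (u_i,u_j)=0\quad\text{for $i+j<2r$},\qquad
  (u_j,u_{2r-j})=(-1)^{r-j}(u_r,u_r).
\end{equation}
We write $a\wedge b$ for the skew endomorphism
$x\mapsto(x,a)b-(x,b)a$.

Begin with case (M), where $\cN_z=f\wedge f_z$. We call $f$
\emph{isotropic} (or superminimal) if
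$(\partial_z^jf,\partial_z^jf)\equiv0$ for all $j\geq1$. If $f$ is not
isotropic, let $r\geq2$ be the first index for which this fails and,
for any vector field $Z$ of type $(1,0)$, set
\begin{equation}
  \label{eq:qM}
  q(Z)=(\dd_Z^rf,\dd_Z^rf).
\end{equation}
By \eqref{eq:iso}, this is tensorial in $Z$, and $\partial_z^jf$ is
orthogonal to $f$ for $1\leq j<2r$. Thus
$\partial_z^jf=\cD_z^{j-1}f_z$ in that range. Since $f_{z\zb}$ is a
multiple of $f$, the vector $\partial_{\zb}\partial_z^rf$ lies in the
span of $f,\dots,\partial_z^{r-1}f$. Hence $q$ is a holomorphic
differential of degree $2r$.

Turn now to case (W) and set $f^{0,1}=\Span{\sigma,\sigma_{\zb}}$. We
recall from \cite[\S1]{Bur19} that $f^{0,1}$ is a $\cD^{0,1}$-stable,
maximal isotropic subbundle of $V$ with
\begin{equation}
  \label{eq:f01}
  \cN_zV^\perp\subseteq f^{0,1}\subseteq\ker\cN_z.
\end{equation}
The operator $\cD_Z$ induces a skew map
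$\beta_Z:f^{0,1}\to V/f^{0,1}\cong(f^{0,1})^*$, which is invertible for
$Z\neq0$ because $(\sigma_z,\sigma_{\zb})\neq0$. By \eqref{eq:gauss}
and \eqref{eq:f01}, the curvature of $\cD$ preserves $f^{0,1}$, so that
$\beta$ is holomorphic with respect to $\cD^{0,1}$. Consider the
composition of maps of rank two bundles
\begin{equation}
  \label{eq:cycle}
  T_Z:\ f^{0,1}\xrightarrow{\ \beta_Z\ }V/f^{0,1}
  \xrightarrow{\ \cN_Z\ }V^\perp\xrightarrow{\ \cN_Z\ }f^{0,1}.
\end{equation}
It is trace-free, since $\beta_Z$ is skew and $\cN_Z^2$ is symmetric.
Its determinant
\begin{equation}
  \label{eq:q6}
  q_6(Z)=\det T_Z
\end{equation}
is a holomorphic differential of degree $6$ (cf.\ \cite{MWW17}).

We call $f$ \emph{superconformal} if its Hopf differential
$\kappa=\cN_z\sigma_z$ satisfies $(\kappa,\kappa)\equiv0$. Suppose that
$q_6\equiv0$ and that $f$ is not superconformal. The last two maps in
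\eqref{eq:cycle} are, up to sign, transposes of each other, so both
have rank at most one. Locally on the dense open set where
$(\kappa,\kappa)\neq0$, we may therefore write
\begin{equation}
  \label{eq:rank1}
  \cN_z=\nu\wedge u,\qquad \nu\in V^\perp,\quad(\nu,\nu)=1,\quad
  u\in f^{0,1},\quad(u,\sigma_z)\neq0.
\end{equation}
Applying $\cD_{\zb}\cN_z=0$ to $\nu$ gives $\cD_{\zb}u=0$. Then
\eqref{eq:gauss} shows that $\cD_{\zb}\cD_zu$ is a multiple of $u$.
Since $\tr\cN_Z^2=0$, the formula
\begin{equation}
  \label{eq:q4}
  q_4(Z)=-\tfrac12\tr\bigl(\cD_Z(\cN_Z)\bigr)^2
\end{equation}
defines a differential on all of $\Sigma$. In the notation of
\eqref{eq:rank1}, $q_4=(\cD_zu,\cD_zu)\,\dd z^4$, which is holomorphic
by what we have just seen. For surfaces in $S^3$, this is the quartic
differential of Bryant \cite{Bry84}.

If $q_4$ vanishes too, then $U=\Span{u,\cD_zu}$ is isotropic. It has
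rank two since $(\cD_zu,\sigma)=-(u,\sigma_z)\neq0$, and so is maximal
isotropic in $V$. It is $\cD_{\zb}$-stable by the last paragraph and
$\cD_z$-stable by \eqref{eq:iso}. As $V$ has signature $(3,1)$,
$U\cap\overline{U}$ is a real null line. This line is $\cD$-parallel
and killed by $\cN$, so it is constant. (It is the dual surface of
\cite[Theorem~2.3]{Bur19}.) By analyticity, all mean curvature spheres
of $f$ pass through one point, and stereographic projection from that
point makes $f$ a minimal surface in $\R^4$.

Define the \emph{principal differential} $q$ of $f$ to be \eqref{eq:qM}
in case (M). In case (W), for $f$ not superconformal, define it to be
$q_6$ if $q_6\not\equiv0$, and otherwise $q_4$ if $q_4\not\equiv0$.
When it exists, $q$ is holomorphic and not identically zero. We have
arrived at the following well-known dichotomy:

\begin{prop}
  \label{th:dichotomy}
  Suppose that $f$ has no principal differential. In case
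  \textup{(M)}, $f$ is isotropic. In case \textup{(W)}, $f$ is
  superconformal or some stereographic projection of $f$ is minimal in
  $\R^4$.
\end{prop}

\section{Killing fields}
\label{sec:killing}

Fix a root $\tau=\lambda^{1/k}$. A \emph{formal Killing field} on an
open subset of $\Sigma$ is a formal Laurent series
$\xi=\sum_{j\geq j_0}\tau^j\xi_j$ of smooth endomorphism fields with
$\dd_\lambda\xi=0$. Products and transposes of formal Killing fields
are again such, and their traces are locally constant.

Write $\nabla=\cD_z+\lambda^{-1}\cN_z$. Given a local frame
$v_1,\dots,v_N$ and integers $w_i$, let $\Lambda$ be the set of linear
combinations of the $\tau^{w_i}v_i$ whose coefficients are formal power
series in $\tau$ of smooth functions. We say that $\Lambda$ is
\emph{adapted of order $s\geq1$} if:
\begin{enumerate}
\item the Gram matrix of the $\tau^{w_i}v_i$ is regular and invertible
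  at $\tau=0$;
\item $\tau^s\nabla$ preserves $\Lambda$, and the endomorphism $B$ that
  it induces on $\Lambda/\tau\Lambda$ is diagonalisable with constant
  characteristic polynomial.
\end{enumerate}
The next lemma is a form of the usual WKB diagonalisation.

\begin{lem}
  \label{th:wkb}
  Let $\Lambda$ be adapted of order $s$. Locally, there is a skew
  formal Killing field $\Xi$ which commutes with all formal Killing
  fields, is conjugate to a constant diagonal matrix with the same
  characteristic polynomial as $B$, and satisfies
  \begin{equation}
    \label{eq:lead}
    \Xi x\equiv\tau^s\nabla x\mod\tau\Lambda,\qquad
    \text{for all $x\in\Lambda$.}
  \end{equation}
\end{lem}

\begin{proof}
  Choose a basis of $\Lambda$ in which $B$ is constant and diagonal.
  Then $\tau^s\nabla=\tau^s\partial_z+B+\tau Y$ for some power series
  $Y$. A change of basis by $1+\tau^jg$ adds $[B,g]$ to the coefficient
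  of $\tau^j$ and leaves the lower coefficients alone. Working order by
  order, we arrange that $[B,Y]=0$. Let $\Xi$ be the endomorphism with
  matrix $B$ in the resulting basis. It commutes with $\nabla$ and
  satisfies \eqref{eq:lead}.

  Let $A$ be a formal Laurent series of matrices such that either $A$
  or $\partial_{\zb}+A$ commutes with $\nabla$. The component $A'$ of
  $A$ in the image of $\ad B$ then satisfies
  \begin{equation*}
    \tau^s\partial_zA'+[B+\tau Y,A']=0.
  \end{equation*}
  The first non-zero coefficient of $A'$ would lie in both the kernel
  and the image of $\ad B$, so $A'=0$. Thus $\Xi$ commutes with all
  formal Killing fields. Since $\dd_\lambda$ is flat, $\Xi$ also
  commutes with $\dd_\lambda^{0,1}$, and so is itself a formal Killing
  field.

  In particular, $\Xi$ commutes with its transpose, so that
  $\Xi+\Xi^t$ is annihilated by a complex polynomial with simple roots.
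  Moreover, $B$ is skew on $\Lambda/\tau\Lambda$ because $\nabla$ is
  metric. Hence $\Xi+\Xi^t$ maps $\Lambda$ into $\tau\Lambda$ and must
  vanish.
\end{proof}

We now apply this to our surfaces. The point is that a coordinate
vector field for $q$ can be read off from $\Xi$.

\begin{prop}
  \label{th:formal}
  Suppose that $f$ has a principal differential $q$, of degree $m$.
  There is a disc in $\Sigma$ with a coordinate in which $q=\dd z^m$,
  and a formal Killing field $\Xi$ on that disc commuting with all
  others, such that, for some integer $\ell$,
  \begin{equation}
    \label{eq:tangent}
    (\Xi\sigma,\sigma_{\zb})=\tau^\ell(\sigma_z,\sigma_{\zb})
    +O(\tau^{\ell+1}).
  \end{equation}
  In case \textup{(W)}, the value of $\Xi$ at each point is a regular
  semisimple element of $\mathfrak{so}_6$ over the field $\C((\tau))$.
\end{prop}

\begin{proof}
  Away from the zeros of $q$, there are coordinates with $q=\dd z^m$.

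  First suppose that $q=q_6$. Take $\lambda=\tau^3$, choose a
  complement $U$ to $f^{0,1}$ in $V$, and let $\Lambda$ be generated by
  \begin{equation*}
    \tau^{-1}f^{0,1}\oplus\tau U\oplus V^\perp.
  \end{equation*}
  The Gram matrix is as required. By \eqref{eq:f01}, $\tau^2\nabla$
  preserves $\Lambda$, and $B$ permutes the three summands by the maps
  in \eqref{eq:cycle}. The characteristic polynomial of $B$ is
  therefore $\det(t^3-T_{\partial_z})=t^6+1$. So $\Lambda$ is adapted of
  order $2$, and Lemma~\ref{th:wkb} gives $\Xi$ with six distinct
  eigenvalues. Apply \eqref{eq:lead} to $\tau^{-1}\sigma$ and pair with
  $\tau^{-1}\sigma_{\zb}$. Since $\nabla\sigma=\sigma_z$, we get
  \eqref{eq:tangent} with $\ell=2$.

  In the remaining cases, $\cN_z=\nu\wedge u$ with $(\nu,\nu)=1$, where
  one of $\nu,u$ lies in $V$ and the other in $V^\perp$. Indeed,
  $\nu=f$ and $u=f_z$ in case (M), while for $q=q_4$ we work where
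  \eqref{eq:rank1} holds and put $r=2$. Set $u_j=\cD_z^{j-1}u$. Then
  \eqref{eq:iso} holds with $(u_r,u_r)=1$, so that
  $\nu,u_1,\dots,u_{2r-1}$ frame a non-degenerate bundle. Let $U$ be
  its orthogonal complement. Take $\lambda=\tau^r$ and let $\Lambda$ be
  generated by $U$ together with
  \begin{equation*}
    e_0=\nu,\qquad e_j=\tau^{j-r}u_j\quad(1\leq j\leq2r-1).
  \end{equation*}
  Again the Gram matrix is as required, by \eqref{eq:iso}. We compute:
  \begin{align*}
    \tau\nabla e_0&=e_1+\tau\cD_z\nu,\\
    \tau\nabla e_j&=e_{j+1}\qquad(1\leq j\leq 2r-2),\\
    \tau\nabla e_{2r-1}&=(-1)^re_0+\tau^ru_{2r}.
  \end{align*}
  Here $\cD_z\nu\in U$, and $\tau^{r-1}u_{2r}\in\Lambda$ because no
  weight exceeds $r-1$. For a section $x$ of $U$, $\nabla x=\cD_zx$ is
  orthogonal to $u_1,\dots,u_{2r-2}$ and so lies in
  $\Span{\nu,u_1}\oplus U\subset\Lambda$. Thus $B$ vanishes on $U$ and
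  has characteristic polynomial $t^{2r}-(-1)^r$ on the span of the
  $e_j$. So $\Lambda$ is adapted of order $1$ and Lemma~\ref{th:wkb}
  supplies $\Xi$.

  In case (M), no weight is less than $1-r$, so \eqref{eq:lead} gives
  $\Xi f=\tau^{1-r}f_z+O(\tau^{2-r})$. This yields \eqref{eq:tangent}
  with $\ell=1-r$.

  When $q=q_4$, $\Xi$ has eigenvalues $\pm1,\pm i,0,0$ and so is
  regular in $\mathfrak{so}_6$. As $\sigma$ is orthogonal to $\nu$ and
  $u_1$, it lies in $\Span{u_1,u_2}\oplus U\subset\Lambda$. Apply
  \eqref{eq:lead} to $\sigma$ and pair with $e_1=\tau^{-1}u$ to get
  \begin{equation*}
    (\Xi\sigma,u)=\tau(\sigma_z,u)+O(\tau^2).
  \end{equation*}
  Now $\sigma$ and $u$ span $f^{0,1}$, while
  $(\Xi\sigma,\sigma)=(\sigma_z,\sigma)=0$. We may therefore replace
  $u$ by $\sigma_{\zb}$, which gives \eqref{eq:tangent} with $\ell=1$.
\end{proof}

This local statement has a global consequence. For minimal surfaces in
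$S^3$, a result of this kind is due to Heller \cite{Hel13}. The first
step of the proof is the ellipticity argument of \cite{BFPP93}.

\begin{prop}
  \label{th:holonomy}
  Suppose that $f$ has a principal differential and that, for
  infinitely many $\lambda$, the holonomy group of $\dd_\lambda$ is
  simultaneously diagonalisable. Then $\Sigma$ is a torus.
\end{prop}

\begin{proof}
  Since $\cD_{\zb}\cN_z=0$, a $\dd_\lambda$-parallel endomorphism field
  $\xi$ on $\Sigma$ satisfies
  \begin{equation*}
    \cD_{\zb}\cD_z\xi=[\cN_z,[\cN_{\zb},\xi]].
  \end{equation*}
  This equation is elliptic and independent of $\lambda$. Its solutions
  form a finite-dimensional space $\cJ$ of real analytic fields. On
  $\cJ$, the condition $\lambda\,\dd_\lambda\xi=0$ is a finite linear
  system, polynomial in $\lambda$, which has maximal rank for all but
  finitely many $\lambda$. At such a value, every solution belongs to a
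  family of solutions that is polynomial in $\lambda$.

  Choose such a value at which the holonomy is diagonalisable. There is
  then a parallel endomorphism field with $N$ distinct eigenvalues. We
  obtain a Killing field $\xi(\lambda)$ on all of $\Sigma$, polynomial
  in $\lambda$, whose characteristic polynomial has non-zero
  discriminant in $\C[\lambda]$.

  The field $\Xi$ of Proposition~\ref{th:formal} commutes with $\xi$.
  At each point of its domain, therefore,
  $\Xi=\sum_{j=0}^{N-1}a_j\xi^j$ with $a_j\in\C((\tau))$. The $a_j$ are
  determined by the linear system
  $\tr(\Xi\xi^i)=\sum_ja_j\tr\xi^{i+j}$, $0\leq i<N$, whose determinant
  is that discriminant. All these traces are constant, so the $a_j$ do
  not depend on the point. It follows that each coefficient of $\Xi$
  extends to a real analytic field on $\Sigma$.

  Let $\Xi_\ell$ be the extended coefficient of $\tau^\ell$. Since $f$
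  is an immersion,
  \begin{equation*}
    Z=\frac{(\Xi_\ell\sigma,\sigma_{\zb})}{(\sigma_z,\sigma_{\zb})}
    \,\partial_z
  \end{equation*}
  is a well-defined, real analytic vector field on $\Sigma$. By
  \eqref{eq:tangent}, $q(Z)=1$ on a disc and hence everywhere. Thus $Z$
  has no zeros.
\end{proof}

\section{Complexification}
\label{sec:complex}

In this section, $\Sigma=\HH/\Gamma$ has genus at least two, with $\HH$
the upper half-plane and $\Gamma\leq\mathrm{PSL}(2,\R)$. The group
$\Gamma$ also acts on the lower half-plane $\overline{\HH}$, so that
$\Gamma\times\Gamma$ acts on
\begin{equation*}
  \Omega=\HH\times\overline{\HH}.
\end{equation*}
We use coordinates $(z,w)$ on $\Omega$ and identify $\HH$ with the
totally real \emph{diagonal} $w=\zb$. A real analytic function on $\HH$
is the restriction of a unique holomorphic germ along the diagonal. We
say that the function \emph{extends} if this germ continues to a
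meromorphic function on $\Omega$. Derivatives and complex conjugates of
functions that extend do so too.

We need the Birkhoff factorisation with parameters
\cite{Mal83}, \cite[Chapter~I, \S5]{Sab07}. Let $M$ be a connected
complex manifold and let $g:M\times\C^\times\to\mathrm{GL}(N,\C)$ be
holomorphic. Say that $g$ \emph{factorises} at $x\in M$ if
$g(x,\cdot)=c^{-1}b$, where $b$ and $c$ are holomorphic and invertible
on $\C$ and $\CP^1\setminus\{0\}$ respectively, and $b(1)=1$. The
factors are then unique. If $g$ factorises at one point, the set $S$
where it does not is either empty or a hypersurface. The factors are
holomorphic off $S$ and, for each fixed $\lambda$, meromorphic on $M$.

Let $\Phi_\lambda:\HH\to\mathrm{SO}(N,\C)$ be the solution of
\begin{equation}
  \label{eq:Phi}
  \Phi_\lambda^{-1}\dd\Phi_\lambda
  =(\lambda^{-1}-1)\cN^{1,0}+(\lambda-1)\cN^{0,1}
\end{equation}
that equals $1$ at a fixed base point. Thus
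$\dd_\lambda=\Phi_\lambda^{-1}\circ\dd\circ\Phi_\lambda$. We continue
$\Phi$ to $\Omega$ by the non-linear d'Alembert formula (cf.\
\cite{Kri80,DPW98,DKP10}).

\begin{lem}
  \label{th:extend}
  The immersion $f$ extends. Moreover, $\Phi$ continues holomorphically
  to the complement of a proper analytic subset $S\subset\Omega$,
  disjoint from the diagonal, and there
  \begin{equation}
    \label{eq:split}
    \Phi_\lambda(z,w)=F(z,\lambda)\,b(z,w,\lambda)^{-1},
  \end{equation}
  with $b$ holomorphic and invertible for all $\lambda\in\C$.
\end{lem}

\begin{proof}
  The commuting operators $\cD_{\zb}+\lambda\cN_{\zb}$ and
  $\partial_{\bar\lambda}$ define a holomorphic vector bundle over
  $\HH\times\C$. This base is Stein and contractible, so the bundle is
  trivial \cite{Gra58}. There is therefore an invertible matrix
  function $b$, entire in $\lambda$, whose columns are killed by
  $\dd_\lambda^{0,1}$. Its value at $\lambda=1$ is holomorphic in $z$
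  and may be taken to be $1$. Set
  $c(\lambda)=\overline{b(1/\bar\lambda)}$. Then $\Phi b=F(z,\lambda)$
  and $\Phi c=G(\zb,\lambda)$, with $F$ and $G$ holomorphic.

  The holomorphic map $g=G(w,\lambda)^{-1}F(z,\lambda)$ on
  $\Omega\times\C^\times$ factorises along the diagonal, with factors
  $b$ and $c$. Its factorisation off $S$ continues $b$, and then
  \eqref{eq:split} continues $\Phi$.

  Now $b_0=b|_{\lambda=0}$ is meromorphic on $\Omega$. Any section over
  $\HH$ that is killed by $\cD^{0,1}$ has the form $b_0h$, with $h$ a
  holomorphic function of $z$, and so extends. In case (M), $f$ is such
  a section. In case (W), the $\cD^{0,1}$-stable bundle $f^{0,1}$ is
  spanned by such sections. Both $f^{0,1}$ and its conjugate are thus
  defined over the field of meromorphic functions on $\Omega$, and so
  is their intersection. This intersection is spanned by
  $\sigma=(f,1)$, so $f$ extends.
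\end{proof}

The extension of $f$ is invariant under the diagonal copy of $\Gamma$.
For the surfaces that come from compact holomorphic curves, it is
invariant under all of $\Gamma\times\Gamma$. A principal differential
rules this out, even up to finite index:

\begin{prop}
  \label{th:noproduct}
  Suppose that $f$ has a principal differential, and let
  $\Gamma'\leq\Gamma$ have finite index. Then the extension of $f$ is
  not invariant under $\Gamma'\times\Gamma'$.
\end{prop}

\begin{proof}
  Suppose that it is. Passing to a finite cover, we may take
  $\Gamma'=\Gamma$. The extensions of $V$ and $\cN$ are then invariant
  under $\Gamma\times\Gamma$, as are the $\dd z$ and $\dd w$ parts of
  $\cN$. Equation \eqref{eq:Phi} persists under continuation, and the
  complement of a proper analytic subset of $\Omega$ is connected.
  Hence
  \begin{equation*}
    \Phi_\lambda(\gamma z,\delta w)
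    =\rho_\lambda(\gamma,\delta)\,\Phi_\lambda(z,w)
  \end{equation*}
  for homomorphisms
  $\rho_\lambda:\Gamma\times\Gamma\to\mathrm{SO}(N,\C)$. Write
  $\rho^+_\lambda(\gamma)=\rho_\lambda(\gamma,1)$ and
  $\rho^-_\lambda(\gamma)=\rho_\lambda(1,\gamma)$. The images of
  $\rho^+_\lambda$ and $\rho^-_\lambda$ commute with each other, and
  $\rho^+_\lambda\rho^-_\lambda$ is the monodromy of $\dd_\lambda$ on
  $\Sigma$. For $|\lambda|=1$, $\Phi_\lambda$ is real on the diagonal,
  so that $\Phi_\lambda(z,w)=\overline{\Phi_\lambda(\bar w,\zb)}$ and
  \begin{equation}
    \label{eq:real}
    \rho^+_\lambda=\overline{\rho^-_\lambda}.
  \end{equation}

  We claim that, for all but countably many $\lambda\in S^1$, the
  matrices $\rho^-_\lambda(\gamma)$ are diagonalisable and commute with
  each other.

  In case (M), the inner product is definite. By \eqref{eq:real}, the
  Hermitian adjoint of $A=\rho^-_\lambda(\gamma)$ is
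  $A^*=\bar A^{-1}=\rho^+_\lambda(\gamma^{-1})$, which commutes with
  $\rho^-_\lambda(\Gamma)$. In particular, $A$ is normal. So $A$ is
  diagonalisable and is a polynomial in $A^*$, and the claim follows.

  In case (W), consider the $\dd_\lambda$-parallel fields
  $M_\gamma=\Phi_\lambda^{-1}\rho^-_\lambda(\gamma)\Phi_\lambda$, with
  values in $\mathrm{SO}(6,\C)$. By \eqref{eq:split}, on a dense open
  subset of $\Omega$,
  \begin{equation*}
    M_\gamma=\Phi_\lambda(z,w)^{-1}\Phi_\lambda(z,\gamma w)
    =b(z,w,\lambda)\,b(z,\gamma w,\lambda)^{-1}.
  \end{equation*}
  The Laurent series of $M_\gamma$ in $\lambda$ therefore has no
  negative powers and, by continuity, this remains true on the
  diagonal. So $M_\gamma$ is entire in $\lambda$ and its Taylor series
  is a formal Killing field, which commutes with the field $\Xi$ of
  Proposition~\ref{th:formal}. Evaluate at a point where $\Xi$ is
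  defined. The centraliser in $\mathrm{SO}_6$ of a regular semisimple
  element of $\mathfrak{so}_6$ is a maximal torus. Thus the $M_\gamma$
  commute and have square-free minimal polynomials over $\C((\tau))$,
  and so also over the subfield of meromorphic functions of
  $\lambda\in\C$. Each $M_\gamma$ is then diagonalisable off a discrete
  set of $\lambda$. Since $\Gamma$ is countable, the claim follows.

  By the claim and \eqref{eq:real}, $\rho_\lambda(\Gamma\times\Gamma)$
  is generated by commuting diagonalisable matrices for infinitely many
  $\lambda$. Proposition~\ref{th:holonomy} now says that $\Sigma$ is a
  torus, a contradiction.
\end{proof}

\section{Algebraic surfaces}
\label{sec:alg}

The complex-valued real analytic functions on $\Sigma$ form an integral
domain, and we work in its field of fractions. Then $f$ is algebraic
exactly when its coordinates generate a field $\C(f)$ of transcendence
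degree two. This condition is M\"obius invariant. By analyticity, it
holds as soon as it holds on a non-empty open subset of $\Sigma$.

Suppose that $f$ is algebraic. Choose two coordinates $x_1,x_2$ of $f$
with $\dd x_1\wedge\dd x_2\not\equiv0$. They form a transcendence basis
of $\C(f)$, so the vector fields $\partial/\partial x_i$ preserve
$\C(f)$ and each of its algebraic extensions. Let
\begin{equation*}
  P=\frac{f_zf_{\zb}^{\,t}}{(f_z,f_{\zb})}
\end{equation*}
be the matrix of the projection onto $\dd f(T^{1,0}\Sigma)$, and let
$K$ be the field generated by the entries of $f$ and $P$. The null
directions of $f$ solve a quadratic equation over $\C(f)$, so $K$ is a
finite extension of $\C(f)$. It is closed under conjugation since
$\bar P=P^t$.

Call a tensor \emph{rational} if its components with respect to
$x_1,x_2$ lie in $K$. Since $\partial f=P\,\dd f$, there is a non-zero
rational vector field $Z$ of type $(1,0)$. The bundles $V$ and
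$f^{0,1}$ are spanned by derivatives of $\sigma$ along $Z$ and
$\bar Z$, and so are defined over $K$. Formulae \eqref{eq:qM},
\eqref{eq:q6} and \eqref{eq:q4} now show that a principal differential
$q$ is rational, and then so is $\bar q$.

We shall play this off against the rigidity of a differential near a
point:

\begin{lem}
  \label{th:germs}
  Let $\eta_1,\eta_2$ be non-zero germs at $0\in\C$ of differentials of
  degree $m\geq1$, with $\eta_1$ holomorphic and $\eta_2$ meromorphic.
  Only finitely many holomorphic germs $h$ satisfy $h(0)=0$ and
  $h^*\eta_2=\eta_1$.
\end{lem}

\begin{proof}
  Let $a_i$ be the order of $\eta_i$ at $0$. If such an $h$ exists,
  with local degree $d$, then $a_1+m=d(a_2+m)$, so that $a_2>-m$. We
  may therefore choose local coordinates in source and target in which
  $\eta_i=t^{a_i}\dd t^m$. Taking $m$-th roots and integrating from $0$
  gives
  \begin{equation*}
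    (a_1+m)^m\,h(t)^{a_2+m}=(a_2+m)^m\,t^{a_1+m},
  \end{equation*}
  which has finitely many holomorphic solutions.
\end{proof}

\begin{prop}
  \label{th:descent}
  Let $\Sigma=\HH/\Gamma$ have genus at least two. Suppose that $f$ is
  algebraic and has a principal differential $q$. Then the extension of
  $f$ is invariant under $\Gamma'\times\Gamma'$ for some
  $\Gamma'\leq\Gamma$ of finite index.
\end{prop}

\begin{proof}
  Take the Zariski closure of the image of $(f,P)$ in a complex
  projective space, normalise it and resolve the remaining singular
  points. The result is a smooth projective surface $X$ with function
  field $K$. By Lemma~\ref{th:extend}, all elements of $K$ extend, so
  that we have a meromorphic map
  \begin{equation*}
    \pi:\Omega\dashrightarrow X,\qquad
    \pi(\gamma z,\gamma w)=\pi(z,w)\quad\text{for $\gamma\in\Gamma$.}
  \end{equation*}
  Near a point of the diagonal, the extension of $(f,P)$ is a
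  holomorphic immersion and so parametrises a smooth local branch of
  the Zariski closure. Normalisation separates this branch from the
  others. Thus \emph{$\pi$ is a local biholomorphism along the
    diagonal}.

  Write $q_1=q(z)\dd z^m$ and $q_2=\overline{q(\bar w)}\,\dd w^m$ for
  the extensions of $q$ and $\bar q$. They are holomorphic on $\Omega$
  and invariant under $\Gamma\times\Gamma$. By rationality,
  $q_i=\pi^*\omega_i$ with $\omega_i=k_i\alpha_i^m$. Here
  $k_i\in K^\times$, and $\alpha_1,\alpha_2$ are rational $1$-forms on
  $X$ with $\alpha_1\wedge\alpha_2\neq0$. Choose an algebraic curve
  $\Delta\subset X$ off which the $k_i$ are regular and non-zero and
  the $\alpha_i$ are regular and linearly independent.

  Since the genus is at least two, $q$ has a zero $p\in\HH$. Set
  \begin{equation*}
    o=(p,\bar p),\qquad L_1=\{p\}\times\overline{\HH},\qquad
    L_2=\HH\times\{\bar p\}.
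  \end{equation*}
  The tensor $q_i$ vanishes at all points of $L_i$, and $\pi$ is a
  local biholomorphism at $o$. Hence $\pi$ maps $L_i$ non-constantly
  into an irreducible component $C_i$ of $\Delta$. Looking near $o$, we
  also see that $\omega_2$ is regular at the generic point of $C_1$ and
  restricts to a non-zero meromorphic differential $\eta$ on the
  normalisation $\tilde C_1$. Since $\omega_2$ vanishes along $C_2$, we
  have $C_2\neq C_1$. Let $\Delta'$ be the union of the components of
  $\Delta$ other than $C_1$.

  For $\gamma\in\Gamma$, define
  \begin{equation*}
    \pi_\gamma(z,w)=\pi(z,\gamma w)=\pi(\gamma^{-1}z,w).
  \end{equation*}
  We shall show that there are only finitely many distinct maps
  $\pi_\gamma$. Observe that $\pi_\gamma^*\omega_i=q_i$. The first
  expression for $\pi_\gamma$ shows that it maps $L_1$ into $C_1$, and
  the second that it maps $L_2$ into $C_2$. Its restriction to $L_1$
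  lifts to a holomorphic map $h_\gamma:\overline{\HH}\to\tilde C_1$
  with
  \begin{equation*}
    h_\gamma=h_1\circ\gamma,\qquad h_\gamma^*\eta=q_2.
  \end{equation*}

  We claim that $h_\gamma(\bar p)$ lies over the finite set
  $C_1\cap\Delta'$. This is clear if $\pi_\gamma$ is holomorphic at
  $o$. In general, make $\pi_\gamma$ holomorphic near $o$ by finitely
  many blow-ups over $o$. On each exceptional curve, $z$ and $w$ are
  constant, so $q_1$ and $q_2$ both restrict to zero. If such a curve
  is not contracted by $\pi_\gamma$, its image must therefore be a
  component of $\Delta$. That component is not $C_1$, since
  $\eta\neq0$. The strict transform of $L_2$ also maps into $\Delta'$.
  Together with the exceptional curves it forms a connected set, so the
  contracted curves map into $\Delta'$ as well. This set meets the
  strict transform of $L_1$ at the point over $o$, which proves the
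  claim.

  By the claim and Lemma~\ref{th:germs}, there are only finitely many
  maps $h_\gamma$. The subgroup $\Gamma_1=\{\gamma\mid h_\gamma=h_1\}$
  thus has finite index in $\Gamma$.

  The maps $\pi_\gamma$ have countably many points of indeterminacy in
  all. Choose $o'\in L_1$, near $o$, at which they are all holomorphic
  and $\pi$ is a local biholomorphism. For $\gamma\in\Gamma_1$, the
  germ $\psi=\pi^{-1}\circ\pi_\gamma$ at $o'$ fixes $L_1$ pointwise and
  preserves both $q_1$ and $q_2$. It follows that
  $\psi(z,w)=(\psi_1(z),w)$, where $\psi_1(p)=p$ and $\psi_1^*q=q$. By
  Lemma~\ref{th:germs} again, there are finitely many such germs, and
  so finitely many $\pi_\gamma$ with $\gamma\in\Gamma_1$.

  Hence $\Gamma'=\{\gamma\mid\pi_\gamma=\pi\}$ has finite index in
  $\Gamma$. The two expressions for $\pi_\gamma$ show that $\pi$, and
  with it $f$, is invariant under $\Gamma'\times\Gamma'$.
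\end{proof}

The conclusions of Propositions~\ref{th:noproduct} and~\ref{th:descent}
are incompatible, and our main result follows.

\begin{thm}
  \label{th:main}
  Let $\Sigma$ be a closed, connected Riemann surface whose genus is
  not one.
  \begin{enumerate}
  \item[\textup{(a)}] A conformal minimal immersion $f:\Sigma\to S^n$
    is algebraic if and only if it is isotropic.
  \item[\textup{(b)}] A conformal Willmore immersion $f:\Sigma\to S^4$
    is algebraic if and only if either it is the twistor projection of
    a holomorphic curve in $\CP^3$, for one of the orientations of
    $S^4$, or some stereographic projection of $f$ is the real part of
    a meromorphic null curve $\Sigma\to\C^4$.
  \end{enumerate}
\end{thm}

\begin{proof}
  Suppose that $f$ is algebraic. Then $f$ has no principal
  differential. In genus zero, this is because all holomorphic
  differentials vanish. In genus at least two, it follows from
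  Propositions~\ref{th:noproduct} and~\ref{th:descent}. We may thus
  apply Proposition~\ref{th:dichotomy}, which settles necessity in (a).

  For (b), a connected, real analytic, superconformal surface has a
  holomorphic twistor lift for one of the orientations of $S^4$
  \cite{Fri84}. This includes the round spheres. Otherwise, a
  stereographic projection $x$ of $f$ is a non-planar minimal immersion
  of $\Sigma$, less finitely many points, into $\R^4$. Near those
  points $x=O(|z|^{-1})$, so $\partial x$ is a meromorphic null
  $1$-form. We show that it is exact by a classical argument.

  Some ratio $g$ of components of $\partial x$ is a non-constant
  meromorphic function. Now $g$ and $\bar g$ are algebraically
  independent elements of $K$, so each coordinate $x_j$ satisfies
  $R(x_j,g,\bar g)=0$ for a non-zero polynomial $R$. Locally,
  $x_j=a+\bar a$ with $\dd a=\partial x_j$. Treat $z$ and $\zb$ as
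  independent variables and fix a generic value of $\zb$. We find that
  $a$ is algebraic over $\C(g)$. So $a$ has finitely many branches, and
  $\partial x_j$ has no periods. Thus $x$ is the real part of a
  meromorphic null curve.

  For the converse, the meromorphic functions on $\Sigma$ and their
  conjugates generate a field of transcendence degree two. In both
  cases of (b), the coordinates of $f$ lie in that field. In (a), an
  isotropic $f$ lies fully in some $S^{2k}$ and spans
  $(\psi\oplus\bar\psi)^\perp$, where $\psi$ is a holomorphic map from
  $\Sigma$ to the space of isotropic $k$-planes in $\C^{2k+1}$
  \cite{Cal67,Cal68}. The coordinates of $f$ are then algebraic over
  the same field.
\end{proof}

A non-orientable surface is algebraic exactly when its oriented double
cover is. The theorem therefore applies to all closed surfaces with
$\chi\neq0$. For example, a minimal surface with $\chi\neq0$ that lies
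fully in an odd-dimensional sphere is never algebraic. In $S^3$, we can
add the theorem of Brendle \cite{Bre13} that an embedded minimal torus
is a Clifford torus, and obtain:

\begin{cor}
  \label{th:lawson}
  No closed, connected, immersed minimal surface in $S^3$ with $\chi<0$
  is algebraic. A closed, embedded minimal surface in $S^3$ is
  algebraic if and only if it is a great sphere or a Clifford torus.
\end{cor}

Thus a polynomial that vanishes on an open piece of Lawson's
$\xi_{m,k}$, with $mk\geq2$, vanishes on all of $S^3$. In terms of
cones, an algebraic minimal hypercone in $\R^4$ that is smooth away
from the origin is a hyperplane or is congruent to
$x_1^2+x_2^2=x_3^2+x_4^2$.

Finally, consider the Willmore energy $\cW=\int(1+|H|^2)$. Its
minimisers among spheres and among tori in $S^3$ \cite{MarNev14} are
algebraic, as is its minimiser among projective planes in $S^4$
\cite{LiYau82}. Minimisers exist, with $\cW<8\pi$, for every orientable
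topological type in $S^3$ and $S^4$ \cite{Kus89,Sim93,BauKuw03}, and for
every non-orientable type in $S^4$ \cite{KKMS26}. Once $\chi<0$, none
of them is algebraic:

\begin{cor}
  \label{th:minimisers}
  Let $f$ be a Willmore immersion into $S^4$ of a closed, connected
  surface with $\chi<0$. If $\cW(f)<8\pi$, or if $f$ is an embedding
  into $S^3$, then $f$ is not algebraic.
\end{cor}

\begin{proof}
  In either case $f$ is an embedding \cite{LiYau82}. Suppose that it is
  algebraic and apply Theorem~\ref{th:main}, on the oriented double
  cover if necessary.

  If a stereographic projection of $f$ is minimal, then it has a single
  end, of multiplicity one. By the monotonicity formula, it is a plane,
  contrary to $\chi<0$.

  So $f$ is superconformal. In $S^3$, this makes $f$ totally umbilic,
  which is again impossible. In $S^4$, the energy of the oriented
  surface is $4\pi d$, where $d$ is the degree of its twistor lift
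  \cite{Fri84}. Thus $\cW(f)<8\pi$ gives $d\leq3$. If the image of the
  lift is a line, $f$ covers a round sphere. Otherwise, the lift is
  birational onto a conic or a cubic, and the genus is at most one.
  Both possibilities contradict $\chi<0$.
\end{proof}

\begin{rems}
  \leavevmode
  \begin{enumerate}
  \item Genus one must be excluded from Theorem~\ref{th:main}: Lawson's
    $\tau_{m,k}$ are algebraic and have a principal differential. The
    hypothesis that $f$ be an immersion is also needed, as branched
    covers of the Clifford torus show.
  \item Two problems remain open. One is to find all algebraic minimal
    tori, even in $S^3$. The other is to treat Willmore surfaces in
    $S^n$ for $n\geq5$. Lemma~\ref{th:extend} holds there with the same
    proof, but Propositions~\ref{th:dichotomy} and~\ref{th:formal} use
    the fact that $V^\perp$ has rank two.
  \end{enumerate}
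\end{rems}

\begin{thebibliography}{99}

\bibitem{BauKuw03} M.~Bauer and E.~Kuwert, \emph{Existence of
    minimizing Willmore surfaces of prescribed genus}, Int. Math. Res.
  Not. (2003), no.~10, 553--576.

\bibitem{Bre13} S.~Brendle, \emph{Embedded minimal tori in $S^3$ and
    the Lawson conjecture}, Acta Math. \textbf{211} (2013), 177--190.

\bibitem{Bry82} R.~L. Bryant, \emph{Conformal and minimal immersions of
    compact surfaces into the $4$-sphere}, J. Differential Geom.
  \textbf{17} (1982), 455--473.

\bibitem{Bry84} R.~L. Bryant, \emph{A duality theorem for Willmore
    surfaces}, J. Differential Geom. \textbf{20} (1984), 23--53.

\bibitem{Bur19} F.~E. Burstall, \emph{On conformal Gauss maps}, Bull.
  Lond. Math. Soc. \textbf{51} (2019), 989--994.

\bibitem{BFPP93} F.~E. Burstall, D.~Ferus, F.~Pedit and U.~Pinkall,
  \emph{Harmonic tori in symmetric spaces and commuting Hamiltonian
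    systems on loop algebras}, Ann. of Math. \textbf{138} (1993),
  173--212.

\bibitem{Cal67} E.~Calabi, \emph{Minimal immersions of surfaces in
    Euclidean spheres}, J. Differential Geom. \textbf{1} (1967),
  111--125.

\bibitem{Cal68} E.~Calabi, \emph{Quelques applications de l'analyse
    complexe aux surfaces d'aire minima}, Topics in Complex Manifolds,
  Presses de l'Universit\'e de Montr\'eal, 1968, 59--81.

\bibitem{DKP10} J.~Dorfmeister, S.-P. Kobayashi and F.~Pedit,
  \emph{Complex surfaces of constant mean curvature fibered by minimal
    surfaces}, Hokkaido Math. J. \textbf{39} (2010), 1--55.

\bibitem{DPW98} J.~Dorfmeister, F.~Pedit and H.~Wu, \emph{Weierstrass
    type representation of harmonic maps into symmetric spaces}, Comm.
  Anal. Geom. \textbf{6} (1998), 633--668.

\bibitem{Eji88} N.~Ejiri, \emph{Willmore surfaces with a duality in
    $S^N(1)$}, Proc. London Math. Soc. \textbf{57} (1988), 383--416.

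\bibitem{Fri84} T.~Friedrich, \emph{On surfaces in four-spaces}, Ann.
  Global Anal. Geom. \textbf{2} (1984), 257--287.

\bibitem{Gra58} H.~Grauert, \emph{Analytische Faserungen \"uber
    holomorph-vollst\"andigen R\"aumen}, Math. Ann. \textbf{135}
  (1958), 263--273.

\bibitem{Hel13} S.~Heller, \emph{Higher genus minimal surfaces in $S^3$
    and stable bundles}, J. Reine Angew. Math. \textbf{685} (2013),
  105--122.

\bibitem{Hsi67} W.-Y. Hsiang, \emph{Remarks on closed minimal
    submanifolds in the standard Riemannian $m$-sphere}, J.
  Differential Geom. \textbf{1} (1967), 257--267.

\bibitem{HsiLaw71} W.-Y. Hsiang and H.~B. Lawson, Jr., \emph{Minimal
    submanifolds of low cohomogeneity}, J. Differential Geom.
  \textbf{5} (1971), 1--38.

\bibitem{KKMS26} M.~Karpukhin, R.~Kusner, P.~McGrath and D.~Stern,
  \emph{Nonorientable minimal surfaces embedded in the round
    $4$-sphere}, arXiv:2608.23890.

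\bibitem{Kri80} I.~M. Krichever, \emph{An analogue of d'Alembert's
    formula for the equations of the principal chiral field and for the
    sine-Gordon equation}, Dokl. Akad. Nauk SSSR \textbf{253} (1980),
  288--292.

\bibitem{Kus89} R.~Kusner, \emph{Comparison surfaces for the Willmore
    problem}, Pacific J. Math. \textbf{138} (1989), 317--345.

\bibitem{Law70} H.~B. Lawson, Jr., \emph{Complete minimal surfaces in
    $S^3$}, Ann. of Math. \textbf{92} (1970), 335--374.

\bibitem{LiYau82} P.~Li and S.-T. Yau, \emph{A new conformal invariant
    and its applications to the Willmore conjecture and the first
    eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982),
  269--291.

\bibitem{MPW25} X.~Ma, F.~Pedit and P.~Wang, \emph{Classification of
    Willmore $2$-spheres in $S^n$}, arXiv:2512.00540.

\bibitem{MWW17} X.~Ma, C.~Wang and P.~Wang, \emph{Classification of
    Willmore two-spheres in the $5$-dimensional sphere}, J.
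  Differential Geom. \textbf{106} (2017), 245--281.

\bibitem{Mal83} B.~Malgrange, \emph{Sur les d\'eformations
    isomonodromiques. I. Singularit\'es r\'eguli\`eres}, Math\'ematique
  et Physique, Progr. Math., vol.~37, Birkh\"auser, 1983, 401--426.

\bibitem{MarNev14} F.~C. Marques and A.~Neves, \emph{Min-max theory and
    the Willmore conjecture}, Ann. of Math. \textbf{179} (2014),
  683--782.

\bibitem{Mon00} S.~Montiel, \emph{Willmore two-spheres in the
    four-sphere}, Trans. Amer. Math. Soc. \textbf{352} (2000),
  4469--4486.

\bibitem{Mus90} E.~Musso, \emph{Willmore surfaces in the four-sphere},
  Ann. Global Anal. Geom. \textbf{8} (1990), 21--41.

\bibitem{Per07} O.~Perdomo, \emph{Characterization of order $3$
    algebraic immersed minimal surfaces of $S^3$}, Geom. Dedicata
  \textbf{129} (2007), 23--34.

\bibitem{Sab07} C.~Sabbah, \emph{Isomonodromic deformations and
    Frobenius manifolds}, Universitext, Springer, 2007.

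\bibitem{Sim93} L.~Simon, \emph{Existence of surfaces minimizing the
    Willmore functional}, Comm. Anal. Geom. \textbf{1} (1993),
  281--326.

\bibitem{Uhl89} K.~Uhlenbeck, \emph{Harmonic maps into Lie groups
    (classical solutions of the chiral model)}, J. Differential Geom.
  \textbf{30} (1989), 1--50.

\end{thebibliography}

\end{document}
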